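\documentclass[a4paper, reqno, 10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem, hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}, leftmargin=2em}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setting}[theorem]{Setting}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
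\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\mint}{\times\mkern-19mu\int}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\Re}{\operatorname{Re}}

\title[Tate Periods and Modular Symbols]{Tate Periods and the Conjectures of Mazur--Tate and Darmon}
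\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the leading term conjecture of Mazur and Tate at split multiplicative primes, and Darmon's conjecture on multiplicative periods, for every elliptic curve over $\Q$ which has no rational isogeny and whose discriminant is not a square.
For an arbitrary elliptic curve over $\Q$ we prove their $\ell$-primary parts at every prime $\ell$, including $2$ and $3$, at which the mod $\ell$ representation is absolutely irreducible.
By level raising we move the period class to a Mumford curve, where it becomes a Kummer class.
A further ingredient is a form of Ihara's lemma at several primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ with conductor $N$, newform $f$ and N\'eron lattice $\Lambda_E\subset\C$.
Its modular symbols are the numbers
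\[
	\{x,y\} \coloneqq 2\pi i\int_x^y f(z)\,dz \,,\qquad\text{for $x,y\in\PP^1(\Q)$.}
\]
At a prime $p$ of multiplicative reduction, let $q_p\in\Q_p^\times$ be the Tate period and put $c_p\coloneqq\ord_p(q_p)$.
The theorem of Greenberg and Stevens \cite{GS} relates the modular symbols to $\log_p(q_p)/c_p$.
This quotient does not change if $q_p$ is raised to a power or multiplied by a root of unity.
Two conjectures predict relations with $q_p$ itself.
One is the leading term conjecture of Mazur and Tate \cite[Conj.\ 6]{MT}.
The other is due to Darmon \cite[Conj.\ 3 and 5]{Dar}, for curves which are alone in their isogeny class; it removes a torsion ambiguity from his construction of Stark--Heegner points.

For prime conductor, de Shalit \cite{dS} proved the tame $\ell$-part of the first conjecture when $\ell\geq5$ does not divide the modular degree; see also \cite{Lec}.
Bergunde and Gehrmann \cite{BG1} treated the order of vanishing.
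Recently Bullach and Honnor \cite{BH} used Kato's Euler system to prove the $\ell$-part whenever $\ell\geq 5$ and the $\ell$-adic Galois image contains $\SL_2(\Z_\ell)$.
Darmon deduced from \cite{GS} that the second conjecture holds up to torsion.
Barrera Salazar and Llerena-C\'ordova \cite{BL} obtained the tame part for Darmon's periods of conductor one from de Shalit's theorem, and noted that \cite{BH} can be used in its place.
These tame results all exclude the primes $2$ and $3$.

\medskip

In this article we prove both conjectures at every prime $\ell$ for which $E[\ell]$ is absolutely irreducible.
We call such primes \emph{non-Eisenstein}, and we let $\Z_E$ be the ring obtained from $\Z$ by inverting the finitely many other primes.
Thus $\Z_E=\Z$ if and only if $E$ has no rational isogeny of prime degree and its discriminant is not a square.

To state the first result, put $\Omega_E\coloneqq\int_{E(\mathbb{R})}|\omega_E|$ for a N\'eron differential $\omega_E$.
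Let $\cG_M\coloneqq(\Z/M)^\times/\{\pm1\}$, and write $\sigma_a$ for the class of $a$.
The modular element of Mazur and Tate is
\[
	\theta_M\coloneqq\frac{1}{\Omega_E}\sum_{a\in(\Z/M)^\times}\Re\,\{\infty,a/M\}\,\sigma_a\ \in\ \Q[\cG_M].
\]
If $M=p^eM'$ with $p\nmid M'$, the reciprocity map $\rec_p\colon\Q_p^\times\to(\Z/M)^\times$ sends $p^ku$, for $u\in\Z_p^\times$, to the class which is $u$ modulo $p^e$ and $p^{-k}$ modulo $M'$.
As in \cite{BH}, we write the conjecture in terms of these maps.

\begin{maintheorem}\label{thm:A}
Let $M>1$, let $S$ be the set of its prime divisors, and assume that $E$ has split multiplicative reduction at every $p\in S$.
Then $\theta_M\in\Z_E[\cG_M]$, the fraction below lies in $\Z_E$, and
\[
	\theta_M\equiv\frac{L(E,1)}{\Omega_E\prod_{p\in S}c_p}\ \prod_{p\in S}\big(\rec_p(q_p)-1\big)\pmod{J^{|S|+1}},
\]
where $J$ is the augmentation ideal of $\Z_E[\cG_M]$.
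\end{maintheorem}

For the second result, let $p$ be any prime of multiplicative reduction.
Let $\Gamma\subset\SL_2(\Z[1/p])$ consist of the matrices which are upper triangular modulo $N/p$.
For an abelian group $W$, put $\MS(W)\coloneqq\Hom(\mathrm{Div}^0\,\PP^1(\Q),W)$.
If $\Z_E=\Z$, there is a unique $\Gamma$-equivariant family of $\Lambda_E$-valued measures $\mu\{x,y\}$ on $\PP^1(\Q_p)$ of total mass zero with $\mu\{x,y\}(\Z_p)=\{x,y\}$, see Section \ref{sec:symbols}.
For $\zeta\in\C_p\setminus\Q_p$, Darmon's cocycle is
\[
	\kappa_\zeta(\gamma)\{x,y\}\coloneqq\mint_{\PP^1(\Q_p)}\frac{t-\gamma\zeta}{t-\zeta}\,d\mu\{x,y\}(t)\ \in\ \Lambda_E\otimes\C_p^\times .
\]

\begin{maintheorem}\label{thm:B}
If $\Z_E=\Z$, then the class of $\kappa_\zeta$ in $H^1\big(\Gamma,\MS(\Lambda_E\otimes\C_p^\times/q_p^\Z)\big)$ is trivial.
In particular, $\kappa_\zeta(\gamma)\{x,y\}\in\Lambda_E\otimes q_p^\Z$ whenever $\gamma\in\Gamma$ fixes $x$ and $y$.
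\end{maintheorem}

Darmon works with the real parts of the modular symbols.
His statements follow by applying a homomorphism $\Lambda_E\to\Z$.

\begin{remarks}\leavevmode
\begin{enumerate}
\item
By a theorem of Duke \cite{Duk}, the curves with $\Z_E=\Z$ have density one when ordered by height.
For these curves both conjectures are proved in full.
\item
Both theorems follow from Theorem \ref{thm:period}, which concerns one non-Eisenstein prime $\ell$ and any set of multiplicative primes.
We also prove a version of Theorem \ref{thm:A} for layers with arbitrary further prime factors (Theorem \ref{thm:layers}).
It extends the corresponding result of \cite{BH} to all non-Eisenstein $\ell$, and needs none of the conditions on Euler factors or on the reduction at $\ell$ imposed there.
\item
We prove nothing at the Eisenstein primes.
Computations of Llerena-C\'ordova \cite{Lle} show that the Mazur--Tate congruence can fail at primes dividing the order of $E(\Q)_{\mathrm{tors}}$, and suggest that it holds at all others.
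Of Darmon's conjecture, only the $2$-part for curves with square discriminant remains open.
\end{enumerate}
\end{remarks}

\subsection*{Overview of the Proof}

Fix a non-Eisenstein prime $\ell$ and a set $S$ of multiplicative primes, and work modulo $\ell^n$.
The group $\GL_2(\Q_p)$ has a canonical $1$-cocycle $z_p$ with values in the Steinberg module tensored with $\Q_p^\times$.
The newform $f$ maps the tensor product of the Steinberg modules, for $p\in S$, to the cohomology of a tower of modular curves.
We show that the image of the product of the $z_p$ vanishes modulo $\bigotimes_{p\in S}q_p$.

We first raise the level at an auxiliary prime $r$, as Bertolini and Darmon do in \cite{BD}.
This moves $f$ to the definite quaternion algebra of discriminant $r$, which uniformises the Shimura curve of discriminant $pr$ at $p$.
There $z_p$ computes the extension class of the toric filtration as a module for the local Galois group (Proposition \ref{prop:mumford}).
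For eigenforms of characteristic zero, this uniformisation compares the periods up to commensurability \cite[Thm.\ 4.10]{BG2}.
We need an exact comparison for eigenforms modulo $\ell^n$.

The main point is that the toric part modulo $\ell$ contains no non-zero submodule for the \emph{global} Galois group (Proposition \ref{prop:toric}).
The proof exchanges the roles of $p$ and $r$, following Ribet \cite{Rib} and Helm \cite{Hel}.
It uses no multiplicity one theorem, and it allows $E[\ell]$ to be trivial at $p$.
As a consequence, the local extension class is controlled by global traces, and these agree with the traces on $E$ (Proposition \ref{prop:step}).

To treat the primes of $S$ one at a time, and to return from level $Nr$ to level $N$, we need a vanishing theorem for group cohomology (Theorem \ref{thm:ihara}).
For a single prime this is Ihara's lemma, which was proved for Shimura curves under additional hypotheses in \cite{DT} and \cite{MS}.

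Finally, Theorem \ref{thm:B} follows by a compactness argument, and Theorem \ref{thm:A} by restriction to split tori.
The latter step uses the cohomological formalism of Spie\ss{} \cite{Spi} and of Bergunde and Gehrmann \cite{BG1}.

\subsection*{Notation and Conventions}

Throughout, $\ell$ is a non-Eisenstein prime, $n\geq1$ and $R\coloneqq\Z/\ell^n$.
We fix a non-empty set $S$ of primes of multiplicative reduction, which may contain $\ell$.
The Fourier coefficients of $f$ are $a_k$, so that $a_p=\pm1$ for $p\in S$.

We write $\Gal_\Q$ for the absolute Galois group, $\Gal_v\subset\Gal_\Q$ for a decomposition group at a prime $v$, $\Frob_v\in\Gal_v$ for a geometric Frobenius element, and $\chi$ for the $\ell$-adic cyclotomic character.
We fix a generator of $\Z_\ell(1)$ and put
\[
	V\coloneqq H^1(E_{\overline\Q},\Z_\ell)=\Hom(\Lambda_E,\Z_\ell).
\]
A \emph{lattice} is a finite free $\Z_\ell$-module.
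A submodule is \emph{saturated} if the quotient by it is torsion-free.

Let $G_v\coloneqq\GL_2(\Q_v)$, and let $G_v^0$ be the subgroup on which the determinant is a unit.
Put
\[
	K_v\coloneqq\GL_2(\Z_v),\qquad w_v\coloneqq\begin{pmatrix}0&1\\v&0\end{pmatrix},\qquad K_v'\coloneqq w_vK_vw_v^{-1},\qquad I_v\coloneqq K_v\cap K_v' .
\]
The group $G_v^0$ acts on the Bruhat--Tits tree with an edge as fundamental domain, and with stabilisers $K_v$, $K_v'$ and $I_v$.
For a finite set of primes $T$, we let $G_T$, $G_T^0$, $I_T$ and $\Z_T$ denote the products over $v\in T$.

The cohomology of these groups is continuous cohomology with discrete coefficients, see \cite{CW}.
If $\phi$ is an equivariant homomorphism and $z$ a cocycle, then $\phi_\ast z$ is the class of $\phi\circ z$.

\section{The Period Cocycle}

\subsection{The Steinberg Module}

Let $\St_p$ be the group of locally constant functions $\PP^1(\Q_p)\to\Z$ modulo constants, with the action $g\varphi\coloneqq\varphi\circ g^{-1}$ of $G_p$.
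Choosing representatives which vanish at $\infty$ identifies $\St_p$ with $C_c^\infty(\Q_p,\Z)$, compatibly with affine transformations.
Homomorphisms out of $\St_p$ are measures of total mass zero, or equivalently harmonic cochains on the tree.
Hence, for a smooth $G_p^0$-module $\Pi$, evaluation at the characteristic function $\one_{\Z_p}$ gives
\begin{equation}\label{eq:harmonic}
	\Hom_{G_p^0}(\St_p,\Pi)=\Ker\big(\Pi^{I_p}\xrightarrow{\ \mathrm{traces}\ }\Pi^{K_p}\oplus\Pi^{K_p'}\big).
\end{equation}

\begin{definition}
Define $F\colon\Q_p^2\setminus\{0\}\to\Q_p^\times$ by $F(x,y)\coloneqq y$ if $x/y\in\Z_p$, and $F(x,y)\coloneqq x$ otherwise.
For $g\in G_p$ put
\[
	z_p(g)\coloneqq\frac{F\circ g^{-1}}{F}\colon\ \PP^1(\Q_p)\lra\Q_p^\times .
\]
Let $\cQ_p\coloneqq\Q_p^\times\otimes R$.
We also write $z_p$ for the induced continuous cocycle $G_p\to\St_p\otimes\cQ_p$.
\end{definition}

Let $a\in\Q_p^\times$ act through $\mathrm{diag}(a,1)$.
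For a homomorphism $\lambda$ out of $\cQ_p$, the definition gives
\begin{equation}\label{eq:torus}
	\lambda\circ z_p(a)=(1-a)(\lambda\cdot\one_{\Z_p}).
\end{equation}
Here the right hand side is a function on $\Q_p^\times$ which extends to $0$ with the value $\lambda(a)$.

For $T\subset S$, let $\St_T\coloneqq\bigotimes_{p\in T}\St_p$ and $\cQ_T\coloneqq\bigotimes_{p\in T}\cQ_p$, with $\cQ_\emptyset=R$.
Put $q_T\coloneqq\bigotimes_{p\in T}q_p\in\cQ_T$.
After ordering $S$, the cross product of the $z_p$ is a $|T|$-cocycle $z_T$ of $G_T$ with values in $\St_T\otimes\cQ_T$.

\subsection{Mumford Curves}

Let $\Omega$ be the Drinfeld upper half plane over $\Q_p$.
For a finite $R$-module $W$, Kummer theory gives $H^1(\Gal_p,W(1))=W\otimes\cQ_p$.
We need the theorem of Manin and Drinfeld in the following form.

\begin{proposition}\label{prop:mumford}
Let $\Gamma'\subset G_p^0$ be discrete, cocompact and torsion-free, and let $X\coloneqq\Gamma'\backslash\Omega$.
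There is an exact sequence of $\Gal_p$-modules
\[
	0\lra H^1(\Gamma',\Z_\ell)\lra H^1(X_{\overline\Q_p},\Z_\ell)\lra\Hom_{\Gamma'}(\St_p,\Z_\ell)(-1)\lra0 ,
\]
compatible with pullback along the maps of such curves induced by elements of $G_p$.
After tensoring with $W(1)$, its connecting homomorphism
\[
	\Hom_{\Gamma'}(\St_p,\Z_\ell)\otimes W\lra H^1(\Gamma',\Z_\ell)\otimes W\otimes\cQ_p
\]
is $\psi\mapsto\psi_\ast z_p$, up to a sign which depends only on conventions.
\end{proposition}
\begin{proof}
Van der Put \cite[Thm.\ 2.1]{vdP} constructs an equivariant exact sequence
\[
	1\lra\Q_p^\times\lra\mathcal{O}^\times(\Omega)\lra\Hom(\St_p,\Z)\lra0 .
\]
The surjection is continuous, and it sends a quotient of two rational linear forms to the corresponding difference of Dirac measures, see \cite[Sect.\ 3.3]{Lin}.
Passing to the limit of Riemann products, we see that a measure $\mu$ is the image of
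\[
	u_\mu(\zeta)\coloneqq\mint\frac{x-\zeta y}{F(x,y)}\,d\mu(x:y).
\]
If $\mu$ is $\Gamma'$-invariant, then $\gamma u_\mu/u_\mu=j_\mu(\gamma)^{-1}$, where $j_\mu(\gamma)$ is the multiplicative integral of $z_p(\gamma)$ against $\mu$.

By \cite{MD} (see also \cite{vdP}), the group $\Pic^0(X)(\overline\Q_p)$ is the quotient of $\Hom(\Gamma',\overline\Q_p^\times)$ by the constant automorphy factors of invertible functions.
By the above, these are the $j_\mu$.
Moreover, $\mu\mapsto j_\mu$ is injective because invariant invertible functions are constant.
Taking Tate modules and twisting by $\Z_\ell(-1)$ gives the sequence.
A lift of $\mu$ to $\Pic^0(X)[\ell^k]$ is an $\ell^k$-th root of $j_\mu$.
So the connecting homomorphism sends $\mu$ to the Kummer class of $j_\mu$.
\end{proof}

\section{Ihara's Lemma at Several Primes}

\subsection{Quaternionic Cohomology}

Put $N'\coloneqq N/\prod_{p\in S}p$, and fix a multiple $N_0\geq3$ of $N'$ which is prime to $S$.
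In Sections 3 and 4, all discriminants and all primes at which we vary the level are prime to $N_0$.

For squarefree $D\geq1$, let $B_D$ be the quaternion algebra over $\Q$ of discriminant $D$.
We call $D$ \emph{definite} or \emph{indefinite} according to $B_D$.
A \emph{level} is a product $K\subset B_D^\times(\mathbb{A}_f)$ of local compact open subgroups which is itself compact open, is maximal at the primes dividing $D$, and is the principal congruence subgroup of level $N_0$ at the primes dividing $N_0$.
Every level is neat.
For indefinite $D$, let $X_D(K)$ be the projective Shimura curve over $\Q$ given by the usual moduli problem.
For definite $D$, let $X_D(K)\coloneqq B_D^\times\backslash B_D^\times(\mathbb{A}_f)/K$.

Let $T_v$ and $S_v$ be the usual Hecke operators, $S_v$ being the central one.
Let $\fm$ be the ideal generated by $\ell$ and by $T_v-a_v$ and $S_v-1$, for all $v$ outside a sufficiently large finite set.
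We put
\[
	\cH_D(K)\coloneqq\begin{cases}H^1\big(X_D(K)_{\overline\Q},\Z_\ell\big)_\fm&\text{if $D$ is indefinite,}\\ H^0\big(X_D(K),\Z_\ell\big)_\fm&\text{if $D$ is definite.}\end{cases}
\]
This is a lattice, and by Chebotarev's theorem it does not depend on the finite set.

Since $V/\ell$ is absolutely irreducible, localisation at $\fm$ kills $H^0$ and $H^2$ of the curves, the contribution of the cusps for $D=1$, and the functions which factor through the reduced norm for definite $D$.
In particular, $\cH_1(K)$ may be computed on the open modular curve, with or without compact supports.
For a normal inclusion of levels $K^\circ\subset K$, the Hochschild--Serre spectral sequence therefore gives
\begin{equation}\label{eq:acyclic}
	\cH_D(K^\circ)^K=\cH_D(K)\qquad\text{and}\qquad H^i\big(K/K^\circ,\cH_D(K^\circ)\big)=0\,,\quad\text{for $i>0$.}
\end{equation}

For indefinite $D$, the space $\cH_D(K)\otimes\overline\Q_\ell$ is a direct sum of two-dimensional representations of $\Gal_\Q$.
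On each of them the Hecke operators act by scalars, and $\Frob_v$ has characteristic polynomial $X^2-T_vX+vS_v$, see \cite{Car86}.
Hence every simple Galois subquotient of $\cH_D(K)/\ell$ is isomorphic to $V/\ell$.

\begin{notation}
We display only the components of the level which matter, as in $\cH_D(I_v)$.
The other components are arbitrary but fixed, and they agree in all terms of a formula.
When we regard $\cH_D$ as a module for $G_T$ or $G_T^0$, where $T$ is prime to $D$, we mean the direct limit over all levels at $T$.
\end{notation}

\subsection{Bad Reduction}

We recall two descriptions of $\cH_D$ at a prime of bad reduction.
Both are compatible with the Hecke operators and with the adelic group action away from that prime, so they pass to the direct limits above.
Let $\alpha,\beta\colon\cH_D(K_v)\to\cH_D(I_v)$ be the degeneracy maps $\alpha(h)\coloneqq h$ and $\beta(h)\coloneqq w_vh$.

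\begin{proposition}\label{prop:DR}
Let $D$ be indefinite and $v\nmid D$.
\begin{enumerate}
\item
There is an embedding $\iota\colon\cH_{Dv}\to\cH_D(I_v)$ with saturated image.
At each finite level, $\Gal_v$ acts on this image through a finite quotient.
\item
If $v\neq\ell$, there is a submodule $\iota(\cH_{Dv})\subset\cF\subset\cH_D(I_v)$ with
\[
	\cF/\iota(\cH_{Dv})\cong\cH_D(K_v)^{\oplus2}\qquad\text{and}\qquad\cH_D(I_v)/\cF\cong\cH_{Dv}.
\]
The maps $\alpha$ and $\beta$ take values in $\cF$.
Modulo $\iota(\cH_{Dv})$ they are $h\mapsto(h,\Frob_vh)$ and $h\mapsto(\Frob_vh,h)$, up to a power of $S_v$ in each entry.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite{DR} and \cite{Buz}, the curve $X_D(I_v)$ has a semistable model over $\Z_v$.
Its special fibre consists of two copies of the reduction of $X_D(K_v)$, which cross at the supersingular points.
These points form the set $X_{Dv}$.
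On one copy the degeneracy maps are the identity and the Frobenius morphism, and on the other they are the Frobenius morphism and the identity, up to central operators.
After localisation at $\fm$, both $H^1$ and $H_1$ of the dual graph are $\cH_{Dv}$.

The map $\iota$ is the pullback from the dual graph.
It is injective modulo $\ell$, also for $v=\ell$, because connected coverings of the graph lift to connected \'etale coverings of the geometric generic fibre.
In (ii), $\cF$ is the cohomology of the special fibre, and the quotient by $\cF$ is given by the vanishing cycles.
See \cite{Rib} or \cite{Raj}.
\end{proof}

For definite $D$ and $p\nmid D$ we put
\[
	A_p(D)\coloneqq H^1(G_p^0,\cH_D)\qquad\text{and}\qquad C_p(D)\coloneqq\Hom_{G_p^0}(\St_p,\cH_D).
\]

\begin{proposition}\label{prop:CD}
Let $D$ be definite and $p\nmid D$, where $p=\ell$ is allowed.
There are exact sequences of lattices
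\begin{gather}
	0\lra\cH_D(K_p)\oplus\cH_D(K_p')\lra\cH_D(I_p)\lra A_p(D)\lra0,\label{eq:A}\\
	0\lra C_p(D)\lra\cH_D(I_p)\lra\cH_D(K_p)\oplus\cH_D(K_p')\lra0,\label{eq:C}\\
	0\lra A_p(D)\lra\cH_{Dp}\xrightarrow{\ \res\ }C_p(D)(-1)\lra0.\label{eq:CD}
\end{gather}
There is an automorphism $\sw_p$ of $\cH_{Dp}$ of finite order which commutes with $\Gal_\Q$ and the Hecke operators, and which induces the action of $w_p$ on $A_p(D)$ and $C_p(D)$.
Moreover, there is an unramified character $\sigma\mapsto\sw_p(\sigma)$ of $\Gal_p$, sending $\Frob_p$ to $\sw_p^{\pm1}$, such that \eqref{eq:CD} is equivariant for the twisted action
\[
	\sigma^\ast\coloneqq\sw_p(\sigma)\,\sigma
\]
on $\cH_{Dp}$ and the trivial action on $A_p(D)$ and $C_p(D)$.
For this action, the connecting homomorphism of \eqref{eq:CD} tensored with $W(1)$ is $\psi\mapsto\pm\psi_\ast z_p$.
\end{proposition}
\begin{proof}
Let $K^p$ be the level away from $p$.
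Then $Y\coloneqq B_D^\times\backslash B_D^\times(\mathbb{A}_f)/K^p$ is a finite union of $G_p^0$-orbits $\Gamma_i\backslash G_p^0$, with $\Gamma_i$ discrete, cocompact and torsion-free.
The quotients of the tree by the $\Gamma_i$ form a finite graph with edges $X_D(I_p)$ and vertices $X_D(K_p)\sqcup X_D(K_p')$.
By strong approximation, its $H^0$ and $H_0$ vanish at $\fm$.
Its cochain and chain complexes thus give \eqref{eq:A} and \eqref{eq:C}.

By the theorem of \v{C}erednik and Drinfeld (\cite[Ch.\ III, Sect.\ 5]{BC}, see also \cite{Var}), the curve $X_{Dp}\otimes\Q_p$ is the unramified twist of
\[
	(Y\times\Omega)/G_p^0=\textstyle\bigsqcup_i\Gamma_i\backslash\Omega
\]
by the automorphism which $w_p^{\pm1}$ induces.
On $X_{Dp}$, this automorphism or its inverse is given by a uniformiser of $B_{Dp}\otimes\Q_p$, so it is defined over $\Q$.
The remaining assertions follow from Proposition \ref{prop:mumford} for the $\Gamma_i$ and Shapiro's lemma.
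\end{proof}

\subsection{Regular Modules}

\begin{definition}
Let $T$ be a finite set of primes.
A \emph{$T$-module} is a smooth torsion-free $\Z_\ell[G_T^0]$-module $\Pi$ such that $\Pi^K$ is finitely generated and $H^i(K,\Pi)=0$ for $i>0$, whenever $K$ is a product of compact open subgroups of the $G_v^0$.
We call it \emph{regular} if $H^i(G_T^0,\Pi/\ell)=0$ for all $i<|T|$.
We write
\[
	\cN_T\Pi\coloneqq H^{|T|}(G_T^0,\Pi).
\]
\end{definition}

By \eqref{eq:acyclic}, $\cH_D$ is a $T$-module if $T$ is prime to $D$.
One may think of $\cN_T\cH_D$ as the quotient of $\cH_D(I_T)$ which is new at all primes of $T$.

\begin{lemma}\label{lem:regular}\leavevmode
\begin{enumerate}
\item
If $\Pi$ is regular, then $\cN_T\Pi$ is a lattice and naturally a quotient of $\Pi^{I_T}$.
For a finitely generated $\Z_\ell$-module $W$, the group $H^i(G_T^0,\Pi\otimes W)$ is $\cN_T\Pi\otimes W$ if $i=|T|$, and zero otherwise.
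\item
Let $0\to\Pi'\to\Pi\to\Pi''\to0$ be an exact sequence of $T$-modules with $\Pi''$ regular.
Then $\Pi'$ is regular if and only if $\Pi$ is.
In that case the sequence stays exact under $\cN_T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G_T^0$ acts on a product of trees with a cube as fundamental domain.
So the cohomology of $\Pi\otimes W$ is computed by $\mathcal{K}\otimes W$, where $\mathcal{K}$ is the complex of invariants of $\Pi$ under the stabilisers of the faces.
This is a complex of lattices in degrees $0,\ldots,|T|$ with last term $\Pi^{I_T}$.
If $\mathcal{K}/\ell$ is exact below the last degree, then $\mathcal{K}$ is a resolution of a lattice.
This proves (i), and (ii) follows from the long exact sequence.
\end{proof}

Our auxiliary primes are supplied by the next lemma and Chebotarev's theorem.

\begin{lemma}\label{lem:element}
Some $g\in\Gal_\Q$ fixes a vector of $V\setminus\ell V$ and is not a scalar on $V/\ell$.
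\end{lemma}
\begin{proof}
A complex conjugation $c$ has this property unless $\ell=2$ and $c$ is trivial on $V/2$.
In that case $c=1-2e$ for an idempotent $e$ of rank one, and $\Gal_\Q$ surjects onto $\GL_2(\F_2)$.
Let $e_{ij}$ denote the matrix units.
All idempotents of rank one in $M_2(\F_2)$ are conjugate.
So $c$ has conjugates whose idempotents reduce to $e_{11}$ and $e_{11}+e_{21}$, and their product $u$ satisfies $u\equiv1+2e_{21}$ modulo $4$.
As $e_{21}^2=0$, we get $u^{2^{j-1}}\equiv1+2^je_{21}$ modulo $2^{j+1}$, for all $j\geq1$.
If $g\equiv1+e_{12}$ modulo $2$, then $\det(g-1)$ is even and
\[
	\det\big(gu^{2^{j-1}}-1\big)\equiv\det(g-1)+2^j\pmod{2^{j+1}}.
\]
By successive approximation we find such a $g$ with $\det(g-1)=0$.
\end{proof}

\begin{theorem}\label{thm:ihara}
Let $T$ be a finite set of primes not dividing $D$.
Then the $T$-module $\cH_D$ is regular.
If $D$ is definite, $p\nmid D$ and $p\notin T$, then $A_p(D)$ and $C_p(D)$ are regular $T$-modules as well.
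\end{theorem}
\begin{proof}
We first deduce the second assertion from the first one for the same $T$.
By \eqref{eq:A}, the module $A_p(D)$ is a torsion-free cokernel of an injection of $T$-modules, so it is a $T$-module.
By \eqref{eq:CD} the same holds for $C_p(D)$.
Now Lemma \ref{lem:regular} (ii), applied to \eqref{eq:C} and then to \eqref{eq:CD}, shows that both are regular.

We prove the first assertion by induction on $|T|$, for all $D$ and all levels at once.
For $T=\emptyset$ there is nothing to show.

Let $D$ be definite, and write $T=T'\sqcup\{p\}$.
By \eqref{eq:A}, the $G_p^0$-cohomology of $\cH_D/\ell$ is $A_p(D)/\ell$, placed in degree one.
Therefore
\[
	H^i(G_T^0,\cH_D/\ell)=H^{i-1}\big(G_{T'}^0,A_p(D)/\ell\big),
\]
and this vanishes for $i<|T|$ by the induction hypothesis.

Now let $D$ be indefinite and $i<|T|$.
We abbreviate $\mathbb{H}^i(\Pi)\coloneqq H^i(G_T^0,\Pi/\ell)$ and suppose that $\mathbb{H}^i(\cH_D)\neq0$.
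This group is a subquotient of a finite sum of modules $\cH_D(K)/\ell$.
So its $\fm$-torsion contains a Galois submodule $V_0\cong V/\ell$.
By Lemma \ref{lem:element} we can choose a prime $r\nmid\ell D$ outside $T$ such that the level at $r$ is $K_r$, the operator $S_r$ is trivial on $V_0$, and the $\Frob_r$-invariants of $V_0$ form a line.

As $Dr$ is definite, we already know that $\mathbb{H}^{i-1}(\cH_{Dr})$ and $\mathbb{H}^i(\cH_{Dr})$ vanish.
So Proposition \ref{prop:DR} (ii) at $r$ gives two injections
\[
	\mathbb{H}^i\big(\cH_D(I_r)\big)\longleftarrow\mathbb{H}^i(\cF)\lra\mathbb{H}^i\big(\cH_D(K_r)\big)^{\oplus2}.
\]
It follows that the kernel of $\alpha-\beta\colon V_0\to\mathbb{H}^i(\cH_D(I_r))$ is the line of $\Frob_r$-invariants.
But $\alpha-\beta$ commutes with $\Gal_\Q$, which contradicts the irreducibility of $V_0$.
\end{proof}

\begin{corollary}\label{cor:iterate}
Let $T$ be as above, let $p\nmid D$ with $p\notin T$, and let $W$ be a finite $R$-module.
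Consider the smooth $G_p$-module $\Pi\coloneqq H^{|T|}(G_T^0,\cH_D)$, formed at infinite level at $p$.
For compact open $K\subset G_p^0$, the module $\Pi\otimes W$ is $K$-acyclic with invariants $\cN_T\cH_D(K)\otimes W$.
Moreover,
\[
	(\Pi\otimes W)^{G_p^0}=0\qquad\text{and}\qquad H^1(G_p^0,\Pi\otimes W)=\cN_{T\cup\{p\}}\cH_D\otimes W .
\]
\end{corollary}
\begin{proof}
The $G_T^0$-cohomology of $\cH_D\otimes W$ is $\Pi\otimes W$, placed in degree $|T|$.
So the claims follow from the Hochschild--Serre spectral sequences for $K\times G_T^0$ and $G_p^0\times G_T^0$, together with \eqref{eq:acyclic} and Theorem \ref{thm:ihara}.
\end{proof}

\section{Periods of Shimura Curves}

In this section $r\nmid\ell NN_0$ is a prime such that $\Frob_r$ is not a scalar on $V/\ell$.

\subsection{The Toric Part}

\begin{setting}\label{set}
Let $p\in S$ and $T\subset S\setminus\{p\}$.
If $p=\ell$, we assume that $T$ is empty.
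We put
\[
	L\coloneqq\cN_T\cH_{pr},\qquad A\coloneqq\cN_TA_p(r),\qquad C\coloneqq\cN_TC_p(r).
\]
By Theorem \ref{thm:ihara}, the sequences \eqref{eq:CD} at $p$ and at $r$ give exact sequences of lattices
\begin{gather}
	0\lra A\lra L\xrightarrow{\ \res\ }C(-1)\lra0,\label{eq:Lp}\\
	0\lra\cN_TA_r(p)\lra L\lra\cN_TC_r(p)(-1)\lra0.\label{eq:Lr}
\end{gather}
\end{setting}

We may assume that $L\neq0$.
Let $\T\subset\End(L)$ be the $\Z_\ell$-algebra generated by the $T_v$ and $S_v$ for $v$ outside a sufficiently large finite set.
Since $L$ is a torsion-free quotient of $\cH_{pr}(I_T)$, the ring $\T$ is reduced and local with residue field $\F_\ell$.
By \cite[Thm.\ 2]{Car94}, absolute irreducibility gives a representation $\rho\colon\Gal_\Q\to\GL_2(\T)$ which lifts $V/\ell$ and satisfies $\tr\rho(\Frob_v)=T_v$.

The induced map $\T[\Gal_\Q]\to M_2(\T)$ is surjective by Nakayama's lemma.
Its kernel kills every two-dimensional summand of $L\otimes\overline\Q_\ell$, and hence it kills $L$.
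So $L$ is an $M_2(\T)$-module, and
\begin{equation}\label{eq:morita}
	L=P\oplus P
\end{equation}
for a $\T$-module $P$, with $\Gal_\Q$ acting through the matrices $\rho(\sigma)$.

The ring $\T[1/\ell]$ is a product of fields.
On an open subgroup of $\Gal_p$, every factor of $\rho[1/\ell]$ has a trivial subrepresentation with quotient a sum of copies of $\chi^{-1}$, by \eqref{eq:Lp}.
As $\chi\det\rho$ has finite order, both pieces are lines.
Hence the vectors of $\T[1/\ell]^2$ with open stabiliser in $\Gal_p$ are the multiples of one vector $(x,y)$, where $x$ and $y$ generate the unit ideal of $\T[1/\ell]$.
It follows that $A=L\cap(x,y)P[1/\ell]$.
We may thus identify $\res$ with
\begin{equation}\label{eq:res}
	P\oplus P\lra xP+yP\,,\quad(b_1,b_2)\longmapsto yb_1-xb_2 .
\end{equation}
The same reasoning at $r$ shows that $\cN_TA_r(p)$ has the same rank as $P$.

The first lemma is a form of Mazur's principle at $r$.

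\begin{lemma}\label{lem:mazur}
There is an isomorphism of $\T$-modules $P\cong\cN_TC_r(p)$.
\end{lemma}
\begin{proof}
As $\Frob_r$ is not a scalar on $V/\ell$, we may choose the basis of $\T^2$ such that $\rho(\Frob_r)=\left(\begin{smallmatrix}0&-d\\1&t\end{smallmatrix}\right)$.
The automorphism $w\coloneqq\sw_r(\Frob_r)^{-1}$ commutes with $M_2(\T)$, so it comes from an automorphism of $P$.
On $\cN_TA_r(p)$ we have $\Frob_r=w$.
Therefore $\cN_TA_r(p)$ lies in the kernel of the surjection
\[
	L\lra P\,,\quad(b_1,b_2)\longmapsto b_1+(t-w)b_2 .
\]
It is saturated and has the same rank as this kernel, so the two are equal.
We conclude by \eqref{eq:Lr}.
\end{proof}

Next we find $P$ inside the cohomology of a modular curve.

\begin{lemma}\label{lem:colon}
There is a $\T$-module $P'$, free of finite rank over $\Z_\ell$, such that
\[
	P\cong\big\{\,b\in P'[1/\ell]\ \big|\ xb\in P'\text{ and }yb\in P'\,\big\}.
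\]
\end{lemma}
\begin{proof}
By \eqref{eq:C} at $r$ and Proposition \ref{prop:DR} at $p$, we have embeddings
\[
	C_r(p)\subset\cH_p(I_r)\xrightarrow{\ \iota\ }\cH_1(I_pI_r).
\]
Both cokernels are regular $T$-modules.
For the first one this follows from \eqref{eq:C}.
For the second one it follows from Proposition \ref{prop:DR} (ii) if $p\neq\ell$, and from Proposition \ref{prop:DR} (i) if $T$ is empty.
By Lemmas \ref{lem:regular} and \ref{lem:mazur}, $P$ is therefore isomorphic to a saturated Hecke submodule $P_0$ of $\cN_T\cH_1(I_pI_r)$.
An open subgroup of $\Gal_p$ acts trivially on $P_0$.

Let $L'$ be the saturation of the $\Z_\ell[\Gal_\Q]$-submodule generated by $P_0$.
The Hecke operators act on $L'$ through $\T$.
As in \eqref{eq:morita}, we get $L'=P'\oplus P'$, with $\Gal_\Q$ acting through $\rho$.
By the definition of $(x,y)$, we have $P_0[1/\ell]=(x,y)P_1$ for a submodule $P_1\subset P'[1/\ell]$.
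Since $P_0$ generates $L'[1/\ell]$, this submodule is all of $P'[1/\ell]$.
As $P_0$ is saturated, we obtain $P_0=L'\cap(x,y)P'[1/\ell]$, which is the claim.
\end{proof}

\begin{proposition}\label{prop:toric}
If $h\in L$ satisfies $\res(\tau h)\in\ell C$ for all $\tau\in\Gal_\Q$, then $h\in\ell L$.
Consequently, for every finite $R$-module $W$, the maps
\[
	n_\tau\coloneqq\res\circ\,\tau\colon\ A\otimes W\lra C\otimes W\,,\qquad\text{for $\tau\in\Gal_\Q$,}
\]
are jointly injective.
\end{proposition}
\begin{proof}
Write $h/\ell=(b_1,b_2)$.
The hypothesis extends by $\T$-linearity to all $\tau\in M_2(\T)$.
Taking matrix units for $\tau$ and using \eqref{eq:res}, we find that $xb_i$ and $yb_i$ lie in $xP+yP$.
Under the isomorphism of Lemma \ref{lem:colon} we have $xP+yP\subset P'$.
The same lemma then gives $b_i\in P$.

As $A$ is saturated in $L$, the second assertion follows for $W=\F_\ell$.
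The general case follows by induction on the length of $W$.
\end{proof}

\subsection{Kummer Classes}

For $T\subset S$ and $g\in G_T$, put $\varepsilon(g)\coloneqq\prod_{p\in T}a_p^{\ord_p\det(g_p)}$.

\begin{definition}
Let $\Pi$ be a $G_T$-module with a commuting action of the Hecke operators.
A homomorphism $\phi\colon\St_T\to\Pi$ is \emph{of type $E$} if $\phi(g\varphi)=\varepsilon(g)\,g\phi(\varphi)$ for all $g\in G_T$, and if its image is killed by $T_v-a_v$ and $S_v-1$ for almost all $v$.
\end{definition}

\begin{proposition}\label{prop:step}
In Setting \ref{set}, let $\Pi\coloneqq H^{|T|}(G_T^0,\cH_r)$, formed at infinite level at $p$.
Let $W$ be a finite $R$-module, and let $\psi\colon\St_p\to\Pi\otimes W$ be of type $E$.
Then $\psi_\ast z_p$ vanishes in $H^1\big(G_p^0,\Pi\otimes W\otimes(\cQ_p/Rq_p)\big)$.
\end{proposition}
\begin{proof}
We apply $\cN_T$ to \eqref{eq:A} and \eqref{eq:C}.
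With \eqref{eq:harmonic} and Corollary \ref{cor:iterate}, this identifies $\Hom_{G_p^0}(\St_p,\Pi\otimes W)$ with $C\otimes W$, and $H^1(G_p^0,\Pi\otimes W')$ with $A\otimes W'$ for every finite $R$-module $W'$.
Let
\[
	\partial\colon C\otimes W\lra H^1\big(\Gal_p,A\otimes W(1)\big)=A\otimes W\otimes\cQ_p
\]
be the connecting homomorphism of \eqref{eq:Lp} for the twisted action.
The sequence \eqref{eq:Lp} is a quotient of \eqref{eq:CD} at level $I_T$, and $\psi$ lifts to that level.
Hence Proposition \ref{prop:CD} and naturality give $\partial\psi=\pm\psi_\ast z_p$.
By Proposition \ref{prop:toric}, it suffices to show that $n_\tau(\partial\psi)$ is a multiple of $\psi\otimes q_p$ for every $\tau\in\Gal_\Q$.

For $\sigma\in\Gal_p$, the endomorphism $\xi\coloneqq\tau(\sigma^\ast-1)$ of $L$ is a $2\times2$ matrix over the commutative ring $\T[\sw_p]\subset\End(P)$.
It kills $A$, and hence the column vector $(x,y)$.
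This implies $(y,-x)\,\xi=\tr(\xi)\,(y,-x)$.
By \eqref{eq:res} we obtain
\[
	\res\circ\,\tau(\sigma^\ast-1)=t(\tau,\sigma)\res,\qquad\text{where}\quad t(\tau,\sigma)\coloneqq\sw_p(\sigma)\tr\rho(\tau\sigma)-\tr\rho(\tau).
\]
Let $h\in L\otimes W$ lift $\psi$.
Then $\partial\psi$ is represented by $\sigma\mapsto(\chi(\sigma)\sigma^\ast-1)h$, and so $n_\tau(\partial\psi)$ is represented by
\begin{equation}\label{eq:cocycle}
	\sigma\longmapsto\chi(\sigma)\,t(\tau,\sigma)\,\psi+(\chi(\sigma)-1)\res(\tau h).
\end{equation}
The second summand is a coboundary with values in $C\otimes W(1)$.

Let $\sigma\mapsto a_p(\sigma)$ be the unramified character of $\Gal_p$ which sends $\Frob_p$ to $a_p$.
As $\psi$ is of type $E$, we have $\sw_p\psi=a_p\psi$.
By Chebotarev's theorem we also have $\tr\rho(\tau')\,\psi=\tr(\tau'\,|\,V)\,\psi$ for all $\tau'\in\Gal_\Q$.
So $t(\tau,\sigma)$ acts on $\psi$ by the scalar
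\[
	t_E(\tau,\sigma)\coloneqq a_p(\sigma)\tr(\tau\sigma\,|\,V)-\tr(\tau\,|\,V).
\]
For the action $\sigma^\ast\coloneqq a_p(\sigma)\sigma$ on $V$, Tate's uniformisation gives an extension
\[
	0\lra\Z_\ell\lra V\lra\Z_\ell(-1)\lra0
\]
whose class is the Kummer class of $q_p^{\pm1}$.
We repeat the computation \eqref{eq:cocycle} for this extension, where $n_\tau$ is multiplication by an element of $\Z_\ell$.
It shows that the cocycle $\sigma\mapsto\chi(\sigma)\,t_E(\tau,\sigma)$ represents an element of $Rq_p\subset\cQ_p$.
Hence $n_\tau(\partial\psi)$ is a multiple of $\psi\otimes q_p$.
\end{proof}

\begin{theorem}\label{thm:definite}
Let $T\subset S$, and let $\phi\colon\St_T\to\cH_r\otimes R$ be of type $E$.
Then the class $\phi_\ast z_T\in\cN_T\cH_r\otimes\cQ_T$ lies in $\cN_T\cH_r\otimes Rq_T$.
\end{theorem}
\begin{proof}
We use induction on $|T|$, for all levels at once.
The case $T=\emptyset$ is trivial.
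Write $T=T'\sqcup\{p\}$, with $p\neq\ell$ unless $T=\{\ell\}$.
Then $p$ and $T'$ are as in Setting \ref{set}.
Put $\Pi\coloneqq H^{|T'|}(G_{T'}^0,\cH_r)$, which is torsion-free, and $W\coloneqq Rq_{T'}$.

For $\varphi\in\St_p$, the homomorphism $\phi(\varphi\otimes-)$ on $\St_{T'}$ is of type $E$ and has finite level at $p$.
By the induction hypothesis, $\psi(\varphi)\coloneqq\phi(\varphi\otimes-)_\ast z_{T'}$ lies in the submodule $\Pi\otimes W$ of $\Pi\otimes\cQ_{T'}$.
The resulting map $\psi\colon\St_p\to\Pi\otimes W$ is of type $E$.

The Hochschild--Serre spectral sequence is natural and compatible with cross products.
So under the isomorphism of Corollary \ref{cor:iterate}, the class $\pm\phi_\ast z_T$ is the image of
\[
	\psi_\ast z_p\in\cN_T\cH_r\otimes W\otimes\cQ_p .
\]
By Proposition \ref{prop:step}, the latter comes from $\cN_T\cH_r\otimes W\otimes Rq_p$.
\end{proof}

\section{Darmon's Periods}

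\subsection{Modular Symbols}\label{sec:symbols}

From now on $\cH_1$ has infinite level at $S$ and, unless indicated otherwise, level $K_v$ at the primes outside $S$ which do not divide $N_0$.
Put $s\coloneqq|S|$ and $\Lambda_\ell\coloneqq\Lambda_E\otimes\Z_\ell$.

Let $\Phi\subset\GL_2(\Z/N_0)$ be the group of matrices which are upper triangular modulo $N'$.
Then $\widetilde G\coloneqq\Ker(\varepsilon\colon G_S\to\{\pm1\})\times\Phi$ acts on $\cH_1$.
Let $\Gamma_S$ be the group of all $\gamma\in\GL_2(\Z[1/S])$ with positive determinant whose diagonal image lies in $\widetilde G$.
We regard the elements of $\cH_1$ as compactly supported classes and integrate them along the paths between cusps on the identity component.
This gives $\Gamma_S$-equivariant maps
\[
	\ev\colon\cH_1\otimes W\lra\MS(W).
\]

\begin{lemma}\label{lem:symbols}
All modular symbols $\{x,y\}$ lie in $\Lambda_E\otimes\Z_{(\ell)}$.
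There is a $\Gal_\Q$-equivariant linear map
\[
	V\lra\Hom_{\widetilde G}(\St_S,\cH_1)\,,\quad\eta\longmapsto\phi_\eta,
\]
such that $\phi_\eta$ is of type $E$ and $\ev(\phi_\eta(\one_{\Z_S}))$ is the symbol $(x,y)\mapsto\eta\{x,y\}$.
\end{lemma}
\begin{proof}
The Manin constant of the optimal curve in the isogeny class of $E$ is $\pm1$ by \cite[Thm.\ 1.1]{CLN}.\footnote{We only use that it is prime to $\ell$. If $\ell^2\nmid N$, this is already contained in \cite{Ces}.}
Since $E[\ell]$ is irreducible, this curve has an isogeny to $E$ of degree prime to $\ell$.
So there is a morphism $\pi\colon X_0(N)\to E$ over $\Q$ with $\pi^\ast\omega_E=c\cdot2\pi if(z)\,dz$, for an integer $c$ prime to $\ell$.

Put $h_\eta\coloneqq c^{-1}\pi^\ast\eta\in\cH_1(I_S)$.
Rationally, this class has a unique lift to compactly supported cohomology with the Hecke eigenvalues of $f$, and this lift is given by $\eta\{x,y\}$.
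Hence $\ev(h_\eta)$ is this symbol, which proves the integrality.

As $f$ is new at $p\in S$, the traces in \eqref{eq:harmonic} kill $h_\eta$.
So there is a unique $G_S^0$-equivariant map $\phi_\eta$ with $\phi_\eta(\one_{\Z_S})=h_\eta$.
The element $w_p$ acts by $-a_p$ on $h_\eta$ and by $-1$ on $\one_{\Z_S}$, and $\Phi$ fixes $h_\eta$.
This gives the remaining assertions.
\end{proof}

We define the $\Gamma_S$-equivariant map $\mu\colon\St_S\to\MS(\Lambda_\ell)$ by $\eta\circ\mu=\ev\circ\,\phi_\eta$ for all $\eta\in V$.
Then $\mu(\one_{\Z_S})\{x,y\}=\{x,y\}$.
By strong approximation, the translates of $\one_{\Z_S}$ under $\Gamma_S\cap\SL_2(\Q)$ generate $\St_S$.
So $\mu$ takes values in the span of the modular symbols and does not depend on $\ell$.
For $S=\{p\}$ it is the family of measures from the introduction.

\subsection{Level Raising}

\begin{theorem}\label{thm:period}
Let $\overline\cQ\coloneqq\cQ_S/Rq_S$.
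Then $\mu_\ast z_S$ vanishes in $H^s\big(\Gamma_S,\MS(\Lambda_\ell\otimes\overline\cQ)\big)$.
\end{theorem}
\begin{proof}
It suffices to show that $(\phi_\eta)_\ast z_S$ vanishes in $H^s(\widetilde G,\cH_1\otimes\overline\cQ)$ for all $\eta\in V$.
By Theorem \ref{thm:ihara}, the cohomology of the normal subgroup $G_S^0$ vanishes below degree $s$.
So restriction to $G_S^0$ is injective in degree $s$, and we have to show that the $\Gal_\Q$-equivariant map
\[
	\delta\colon V\lra\cN_S\cH_1\otimes\overline\cQ\,,\quad\eta\longmapsto(\phi_\eta)_\ast z_S,
\]
is zero.

By Lemma \ref{lem:element} there are a prime $r\nmid\ell NN_0$ and a vector $\eta\in V\setminus\ell V$ such that $\Frob_r$ fixes $\eta$ modulo $\ell^n$ and is not a scalar on $V/\ell$.
Then $\Frob_r$ and $S_r$ fix the image of $\phi_\eta$ in $\cH_1(K_r)\otimes R$.
By Proposition \ref{prop:DR} (ii), there is a unique map $\phi\colon\St_S\to\cH_r\otimes R$ with
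\[
	\iota\circ\phi\equiv(\alpha-\beta)\circ\phi_\eta\pmod{\ell^n}.
\]
It is of type $E$.
Theorem \ref{thm:definite} shows that $\phi_\ast z_S$ vanishes in $\cN_S\cH_r\otimes\overline\cQ$.
Therefore $\alpha(\delta(\eta))=\beta(\delta(\eta))$ in $\cN_S\cH_1(I_r)\otimes\overline\cQ$.

This means that $\delta(\eta)$ is fixed by $K_r$ and by $K_r'$, and hence by $G_r^0$.
By Corollary \ref{cor:iterate} it is zero.
As $V/\ell$ is irreducible, $\eta$ generates $V$ over $\Z_\ell[\Gal_\Q]$, and so $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $S=\{p\}$, so that $\Gamma\subset\Gamma_S$.
By Lemma \ref{lem:symbols} for all $\ell$, the measures $\mu\{x,y\}$ take values in $\Lambda_E$.
The group $W\coloneqq\Lambda_E\otimes\Q_p^\times/q_p^\Z$ is profinite and equal to $\varprojlim_mW/mW$.
Integrating $z_p(\gamma)$ multiplicatively against $\mu$ gives a cocycle $\kappa\colon\Gamma\to\MS(W)$.

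By Theorem \ref{thm:period} for all $\ell$ and $n$, this cocycle is a coboundary modulo every $m\geq1$.
So the elements of the compact group $\MS(W)$ whose coboundary is congruent to $\kappa$ modulo $m$ form a non-empty closed set.
These sets have a common element, and hence $\kappa$ is a coboundary.

Finally, $\kappa_\zeta$ is obtained in the same way from the linear form $x-\zeta y$ in place of $F$.
The two cocycles therefore differ by the coboundary of the multiplicative integral of $(x-\zeta y)/F(x,y)$.
\end{proof}

\section{Leading Terms of Mazur--Tate Elements}

In this section $E$ has split multiplicative reduction at every $p\in S$, and $M$ is a positive integer whose set of prime divisors is $S$.

\subsection{General Layers}

Let $m\geq1$ be prime to $M$, and let $\cG\coloneqq(\Z/Mm)^\times=(\Z/M)^\times\times(\Z/m)^\times$.
For $p\in S$ we have the reciprocity map $\rec_p\colon\Q_p^\times\to\cG$.
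Let $J_p\subset\Z_\ell[\cG]$ be the ideal generated by all $\rec_p(a)-1$, and put
\[
	\fA\coloneqq\prod_{p\in S}J_p\qquad\text{and}\qquad J_S\coloneqq\sum_{p\in S}J_p .
\]
Let $\cD\subset\cG$ be generated by the images of the $\rec_p$, and let $U\subset\Q^\times$ be generated by $S$.
Then $\cG/\cD$ is the quotient of $(\Z/m)^\times$ by the image of $U$.
For $k\geq1$ we put
\[
	\vartheta_k\coloneqq\sum_{a\in(\Z/k)^\times}\{\infty,a/k\}\,\sigma_a\ \in\ \Lambda_\ell[(\Z/k)^\times].
\]

\begin{theorem}\label{thm:layers}
The image of $\vartheta_m$ in $\Lambda_\ell[\cG/\cD]$ is of the form $\big(\prod_{p\in S}c_p\big)\,\vartheta'$ with $\vartheta'\in\Lambda_\ell[\cG/\cD]$, and
\[
	\vartheta_{Mm}\equiv\vartheta'\prod_{p\in S}\big(\rec_p(q_p)-1\big)\pmod{\Lambda_\ell\otimes J_S\fA}.
\]
\end{theorem}
\begin{proof}
After composing with an arbitrary $\eta\in V$, we may regard all symbols as $\Z_\ell$-valued.
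We identify an affine map $t\mapsto at+b$ with the matrix $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$.
In this way $U\subset\Gamma_S$.

\smallskip
\emph{Step 1: Measures.}
For $b\in\Z[1/S]$, put $h_b(t)\coloneqq b-mt$, and define a functional on $\St_S$ by
\[
	\nu_b(\varphi)\coloneqq\mu(\varphi\circ h_b)\{\infty,b/m\}.
\]
If $u\in U$ and $b'\equiv ub$ modulo $m$, then $h_{b'}^{-1}uh_b$ lies in $\Gamma_S$, fixes $\infty$ and sends $b/m$ to $b'/m$.
Hence $\nu_b$ depends only on $b$ modulo $m$, and $\nu_{ub}(u\varphi)=\nu_b(\varphi)$.
For $b\in\Z$ we have
\begin{equation}\label{eq:values}
	\nu_b(\one_{\Z_S})=\{\infty,b/m\}\qquad\text{and}\qquad\nu_b(\one_{b+M\Z_S})=\{\infty,b/(Mm)\}.
\end{equation}
For a $U$-orbit $O\subset(\Z/m)^\times$, the functional $\nu_O\coloneqq\sum_{b\in O}\nu_b$ is $U$-invariant.

\smallskip
\emph{Step 2: Periods.}
Write $S=\{p_1,\ldots,p_s\}$.
The fundamental class $[U]\in H_s(U,\Z)$ is represented by the alternating sum of the permutations of $(p_1,\ldots,p_s)$.
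We put
\[
	\Theta_O\coloneqq\big\langle(\nu_O)_\ast z_S,[U]\big\rangle\in\cQ_S .
\]
Let $U_1\coloneqq\Ker(U\to(\Z/m)^\times)$ and $b\in O$.
The subgroup $h_b^{-1}U_1h_b$ of $\Gamma_S$ fixes $\infty$ and $b/m$.
We restrict the class of Theorem \ref{thm:period} to it and evaluate at $\{\infty,b/m\}$.
Conjugation by $h_b\in G_S$ preserves the class of $z_S$.
So $(\nu_b)_\ast z_S$ vanishes in $H^s(U_1,\cQ_S/Rq_S)$.
Its corestriction to $U$ is $(\nu_O)_\ast z_S$ by the projection formula, and hence $\Theta_O\in Rq_S$.

By \eqref{eq:torus}, the cocycle $\ord_p\circ\,z_p$ vanishes on $\Z_p^\times$ and sends $p$ to $\one_{p\Z_p}$.
So only the identity permutation contributes to $(\bigotimes_p\ord_p)(\Theta_O)$, and this element of $R$ equals
\[
	\nu_O(\one_{p_1\cdots p_s\Z_S})=\nu_O(\one_{\Z_S}).
\]
On the other hand, $(\bigotimes_p\ord_p)(q_S)=\prod_pc_p$.
As $n$ is arbitrary, we conclude that
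\[
	k_O\coloneqq\nu_O(\one_{\Z_S})\Big/\prod_{p\in S}c_p
\]
lies in $\Z_\ell$.
By \eqref{eq:values}, the first claim follows, with $\vartheta'=\sum_Ok_O\sigma_O$.
Moreover, if $\ell^e$ exactly divides $\prod_pc_p$ and $n\geq e$, then
\begin{equation}\label{eq:Theta}
	\Theta_O\equiv k_O\,q_S\pmod{\ell^{n-e}\cQ_S}.
\end{equation}

\smallskip
\emph{Step 3: Twisted cocycles.}
On $C_c^\infty(\Q_p,\Z_\ell[\cG])$ we let $a\in\Q_p^\times$ act by $a\star\varphi\coloneqq\rec_p(a)\,(a\varphi)$.
The tensor product of these modules over $\Z_\ell[\cG]$ is $\St_S\otimes\Z_\ell[\cG]$.
For $u\in U$ we have $\prod_p\rec_p(u)=(1,u^{-1})\in\cG$.
Therefore the $\Z_\ell[\cG]$-linear functional
\[
	\nu\coloneqq\sum_{b\in(\Z/m)^\times}\sigma_{(1,b)}\,\nu_b
\]
is invariant under the twisted action of $U$.
Consider the twisted cocycles
\[
	y_p(a)\coloneqq\rec_p\cdot(\one_{\Z_p}-\one_{a\Z_p}).
\]
They vanish on $\Z_p^\times$, and $y_p(p)=\rec_p\cdot\one_{\Z_p^\times}$ is fixed by the twisted action of $\Z_p^\times$.
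If $y$ is their cross product, then \eqref{eq:values} gives
\[
	\big\langle\nu_\ast y,[U]\big\rangle=\nu\Big(\bigotimes_{p\in S}\rec_p\cdot\one_{\Z_p^\times}\Big)=\vartheta_{Mm}.
\]

We may change $y_p$ by the coboundary of $\one_{\Z_p}$.
This replaces it by
\[
	y_p'(a)=(\rec_p-1)\cdot\one_{\Z_p}-\big(\rec_p-\rec_p(a)\big)\cdot\one_{a\Z_p},
\]
whose values are $J_p$-valued functions.
Let $\lambda_p\colon\Q_p^\times\to J_p/J_p^2$ be the homomorphism $a\mapsto\rec_p(a)-1$.
We take $n$ so large that $\ell^{n-e}$ kills the finite groups $J_p/J_p^2$.
Then \eqref{eq:torus} shows that $y_p'\equiv\lambda_p\circ z_p$ modulo $J_p^2$.
The product of the $\lambda_p$ is a map $\lambda\colon\cQ_S\to\fA/J_S\fA$.
On its target $\cD$ acts trivially, so the twist disappears there and $\nu$ becomes $\sum_O\sigma_O\nu_O$.
With \eqref{eq:Theta} we obtain
\[
	\vartheta_{Mm}\equiv\sum_O\sigma_O\,\lambda(\Theta_O)\equiv\sum_Ok_O\sigma_O\prod_{p\in S}\big(\rec_p(q_p)-1\big)\pmod{J_S\fA}.\qedhere
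\]
\end{proof}

\subsection{The Real Part}

Put $[x]\coloneqq2\Re\,\{\infty,x\}/\Omega_E$.
Since $\Re\Lambda_E=\frac12\Omega_E\Z$, Lemma \ref{lem:symbols} gives $[x]\in\Z_{(\ell)}$.
The complex conjugate of $\{\infty,x\}$ is $\{\infty,-x\}$, so $[-x]=[x]$.
We have
\[
	\theta_M=\frac12\sum_{a\in(\Z/M)^\times}[a/M]\,\sigma_a\qquad\text{and}\qquad\frac{L(E,1)}{\Omega_E}=\frac12\,[0].
\]
At $\ell=2$ the factor $\frac12$ needs an extra argument.

\begin{proof}[Proof of Theorem \ref{thm:A}]
It suffices to prove the assertions over $\Z_\ell$ for every non-Eisenstein prime $\ell$.
If $M>2$, then $\theta_M\in\Z_\ell[\cG_M]$ because $[-x]=[x]$.
If $M=2$, then $[0]+[1/2]=a_2[0]$ shows that $\theta_M=0$.
Let $\Delta$ be the discriminant of $E$.

Suppose first that $\ell$ is odd or that $\Delta<0$.
Then there is $\eta\in V$ with
\[
	\eta(\omega)+\eta(\overline\omega)=2\Re(\omega)/\Omega_E\,,\qquad\text{for all $\omega\in\Lambda_E$.}
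\]
For odd $\ell$ we take $\Re(\omega)/\Omega_E$.
For $\Delta<0$, the lattice $\Lambda_E$ has a basis $\omega_0,\overline\omega_0$ with sum $\Omega_E$, and we take the first coordinate.
Now $\eta(\vartheta_M)$ maps to $\theta_M$, and $\eta(\vartheta_1)=\frac12[0]$.
So the claim is Theorem \ref{thm:layers} for $m=1$.

Suppose now that $\ell=2$ and $\Delta>0$.
The field $\Q(E[2])$ has Galois group $\GL_2(\F_2)$.
So it meets the abelian field $\Q(i,\sqrt\Delta,\sqrt p:p\in S)$ in the real field $\Q(\sqrt\Delta)$.
Hence there is a prime $m\nmid2N$ whose Frobenius has order $3$ on the first field and is complex conjugation on the second.
Then $a_m$ is odd, every $p\in S$ is a square modulo $m$, and $-1$ is not.

We apply Theorem \ref{thm:layers} with this $m$ and compose with $2\Re/\Omega_E$.
Then we apply the map $\Z_2[\cG]\to\Z_2[\cG_M]$ which sends $\sigma_k$ to $\sigma_k$ if $k$ is a square modulo $m$, and to $0$ otherwise.
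This map is $\Z_2[\cD]$-linear, so it sends $J_S\fA$ into $J^{s+1}$.
Exactly one of $k$ and $-k$ is a square modulo $m$.
Together with the Hecke relation
\[
	a_m[x]=[mx]+\sum_{j=0}^{m-1}\big[(x+j)/m\big],
\]
this shows that $\vartheta_{Mm}$ is sent to $(a_m-\sigma_m-\sigma_m^{-1})\,\theta_M$.
Likewise, the sum of the $[b/m]$ over the non-zero squares $b$ is $\frac12(a_m-2)[0]$.
We conclude that $(a_m-2)[0]/(2\prod_pc_p)$ lies in $\Z_2$ and that
\[
	(a_m-\sigma_m-\sigma_m^{-1})\,\theta_M\equiv(a_m-2)\,\frac{[0]}{2\prod_{p\in S}c_p}\prod_{p\in S}\big(\rec_p(q_p)-1\big)\pmod{J^{s+1}}.
\]
The element $a_m-\sigma_m-\sigma_m^{-1}$ is congruent to the odd integer $a_m-2$ modulo $J$.
So it is a unit modulo $J^{s+1}$, and it acts as $a_m-2$ on $J^s/J^{s+1}$.
Dividing by it gives the theorem.
\end{proof}

\end{document}
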